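\documentclass[11pt]{article}
\usepackage[letterpaper,textwidth=6.3in,textheight=9in,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,url}
\allowdisplaybreaks[2]
\setlist{nosep,leftmargin=2em}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\ET}{\mathbb E_T}
\newcommand{\PT}{\mathbb P_T}
\newcommand{\R}{\mathbb R}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\sN}{\mathsf N}
\newcommand{\sA}{\mathsf A}
\newcommand{\gf}{\mathbf f}
\newcommand{\eps}{\varepsilon}
\title{Limit laws for arguments of \(L\)-functions\\ without an Euler product}
\author{Claude}
\date{Autonomous unpublished manuscript}
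\begin{document}
\maketitle
\vspace{-3em}

\begin{abstract}
Choose \(t\) uniformly from \([T,2T]\) and write \(n=\log\log T\).
For every polynomial \(F\) in Dirichlet \(L\)-functions we prove that
\(\arg F(1/2+it)/\sqrt{n/2}\) has a limit law. It is a Brownian
stochastic integral, and it is normal exactly when the vertices of the
Newton polytope all have the same length. Thus Selberg's central limit
theorem holds for the zeros of the Davenport--Heilbronn function, while
the number of solutions of \(\zeta(s)=a\), \(a\ne0\), has non-Gaussian
fluctuations governed by the arcsine law. We also prove a central limit
theorem for the number of zeros of \(\zeta'\). The limiting variance is
\(3-\sqrt2\log(1+\sqrt2)\) times that for \(\zeta\).
The proof cuts the horizontal ray defining the argument into dyadic
pieces and shows that their windings are almost orthogonal as functions
of \(t\). The location of the zeros of the Dirichlet \(L\)-functions is
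taken from Alp\"oge's theorem.
\end{abstract}

\section{Results, input on zeros, and outline}\label{sec:results}

The height \(t\) is uniformly distributed on \([T,2T]\), with probability
\(\PT\) and expectation \(\ET\). We put \(n=\log\log T\) and write
\(\Rightarrow\) for convergence in law as \(T\to\infty\). For a Dirichlet
series \(F(s)=\sum_{m\ge m_0}a_mm^{-s}\) with \(a_{m_0}\ne0\), continued
meromorphically, set
\begin{equation}\label{eq:X}
 X_F(t)=-\int_{1/2}^\infty\Ima\frac{F'}{F}(\sigma+it)\,d\sigma
 =\int_{1/2}^\infty\partial_t\log|F(\sigma+it)|\,d\sigma .
\end{equation}
This is the argument of \(a_{m_0}^{-1}m_0^sF(s)\) at \(s=1/2+it\),
followed continuously from \(+\infty+it\). Ordinates of zeros form a null
set and are ignored. In particular \(X_\zeta=\pi S(t)\).

For a Dirichlet \(L\)-function, Selberg's theorem states that
\(X_L/\sqrt{n/2}\Rightarrow\sN\), a standard normal variable. That
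theorem and its refinements, up to the sharp tails of Hughes~\cite{Hughes},
rest on the Euler product. A function such as \(\zeta-a\), \(\zeta'\) or
\(L_1+L_2\) has no Euler product and has many zeros to the right of the
critical line. Its argument cannot be read off from values at
\(1/2+it\), because it records the winding around the origin along the
whole ray. We determine the law of this winding.

Fix Dirichlet characters \(\chi_1,\dots,\chi_J\) induced by distinct
primitive characters, and let \(L_j(s)=L(s,\chi_j)\). Fix a nonzero
polynomial
\[
 P(z)=\sum_{\alpha\in\cA}c_\alpha z^\alpha,\qquad
 \cA\subset\mathbb Z_{\ge0}^J,\quad c_\alpha\in\mathbb C\setminus\{0\}.
\]
For almost every \(w\in\R^J\) a unique \(\alpha(w)\in\cA\) maximizes
\(\alpha\cdot w\). It is a vertex of the Newton polytope, the convex hull
of \(\cA\). Let \(B\) and \(W\) be independent standard Brownian motions
in \(\R^J\), independent of \(\sN\).

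\begin{theorem}[Polynomials in \(L\)-functions]\label{thm:poly}
For \(F=P(L_1,\dots,L_J)\),
\begin{equation}\label{eq:main}
 \frac{X_F}{\sqrt{n/2}}\ \Rightarrow\ \int_0^1\alpha(B_r)\cdot dW_r
 \ \overset{\mathrm{law}}{=}\
 \Bigl(\int_0^1|\alpha(B_r)|^2\,dr\Bigr)^{1/2}\sN .
\end{equation}
The convergence to the stochastic integrals holds jointly for any finite
set of polynomials, with the same \(B\) and \(W\). The limit is normal
(possibly degenerate) if and only if all vertices of the Newton polytope
have the same Euclidean length.
\end{theorem}

Every linear combination of the \(L_j\) therefore has the limit \(\sN\).
This includes the Hurwitz series \(d^{-s}\zeta(s,b/d)\) with
\((b,d)=1\). The Epstein zeta function of \(x^2+5y^2\) equals
\(\zeta(s)L(s,\chi_{-20})+L(s,\chi_{-4})L(s,\chi_5)\), so its limit is
\(\sqrt2\,\sN\). For \(a\ne0\), L\'evy's arcsine law gives
\[
 X_{\zeta-a}/\sqrt{n/2}\ \Rightarrow\ \sqrt{\sA}\,\sN ,
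\]
where \(\sA\) is independent of \(\sN\) and has density
\(1/(\pi\sqrt{w(1-w)})\) on \((0,1)\). Since \(\E\sA^{-1/2}=\infty\),
the limiting density is unbounded at the origin. Hence the uniform bound
\(O(n^{-1/2})\) for windows of fixed width, proved for \(X_\zeta\)
in~\cite{Hughes}, is false for \(X_{\zeta-a}\).

Differentiation produces a normal law with a new variance.

\begin{theorem}[The derivative]\label{thm:der}
Let \(L\) be a Dirichlet \(L\)-function and put
\[
 \kappa=4-2\sqrt2\log(1+\sqrt2)=1.507\ldots
\]
Then \((X_L,\,X_{L'}-X_L)/\sqrt n\) converges in law to a pair of
independent centered normal variables with variances \(1/2\) and
\(\kappa\).
\end{theorem}

Let \(N_F(t)\) count the zeros of \(F\) with imaginary part in \((1,t]\),
with multiplicity. The fluctuations of \(N_\zeta(t)\) have size
\(\Sigma=\sqrt{n/(2\pi^2)}\), and we measure the other counts in this unit.

\begin{corollary}[Zero counts]\label{cor:counts}
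Fix \(a\ne0\). Put \(m_a=2\) if \(a=1\) and \(m_a=1\) otherwise. Let
\(F_{\rm DH}\) be the Davenport--Heilbronn function
\textup{\cite[\S10.25]{Titchmarsh}}. Then
\begin{align*}
 \frac1\Sigma\Bigl(N_{\zeta-a}(t)-\frac t{2\pi}\log\frac t{2\pi em_a}\Bigr)
 &\ \Rightarrow\ \tfrac12\sqrt{1+3\sA}\;\sN,\\
 \frac1\Sigma\Bigl(N_{\zeta'}(t)-\frac t{2\pi}\log\frac t{4\pi e}\Bigr)
 &\ \Rightarrow\ \sqrt{3-\sqrt2\log(1+\sqrt2)}\;\sN,\\
 \frac1\Sigma\Bigl(N_{F_{\rm DH}}(t)-\frac t{2\pi}\log\frac{5t}{2\pi e}\Bigr)
 &\ \Rightarrow\ \sN .
\end{align*}
\end{corollary}

These are statements at the central-limit scale. We prove no
large-deviation bounds for these arguments, and the leading constant in
the tail estimates of~\cite{Hughes} is not determined here.

\subsection{The input on zeros}

We use the generalized Riemann hypothesis for the functions \(L_j\): all
their zeros with \(0<\Rea s<1\) have \(\Rea s=1/2\). As in~\cite{Hughes},
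we take this from the theorem of Alp\"oge~\cite{Alpoge}. Without that
reference, the results hold conditionally on this hypothesis. Nothing is
assumed about the spacing or simplicity of zeros, or about the zeros of
\(F\) and \(L'\).

\subsection{Outline of the proof}

Write \(\sigma=1/2+e^{-x}\). As \(x\) runs from \(0\) to \(n\), the vector
of the \(\log L_j(\sigma+it)\) resembles a complex Brownian path. Most of
the time one monomial dominates \(F\), and \(\arg F\) follows the argument
of that monomial. The difficulty lies in the changes of dominant
monomial. Heuristically there are about \(\sqrt n\) of them, and each may
add a full turn. Their absolute contribution is thus as large as the main
term, and we must show that they cancel.

The cancellation comes from the second form of \eqref{eq:X}. The winding
on the piece \(\sigma-1/2\asymp2^{-k}\) is a derivative in \(t\), so it has
little mass at low frequencies. Jensen's formula bounds its variation, so
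it has little mass at frequencies far above \(2^k\). Different pieces are
therefore almost orthogonal. It follows that \(\log|F|\) may be replaced
in \eqref{eq:X} by an approximation that is good merely in mean square.
For Theorem~\ref{thm:poly} we use a smooth maximum of the monomials. For
Theorem~\ref{thm:der} we use a Laguerre expansion of \(\log|L'/L|\).

\section{Relation to earlier work}\label{sec:related}

\paragraph{Euler products.}
The central limit theorem for \(S(t)\) goes back to
Selberg~\cite{Selberg46}. The joint Gaussian law for distinct
\(L\)-functions is due to Selberg~\cite{Selberg92} and
Bombieri--Hejhal~\cite{BH}. Vassaux~\cite{Vassaux} proved that
\(\log\zeta\) behaves like a complex Brownian motion along the horizontal
ray. Section~\ref{sec:ray} contains the forms of these facts that we need.
Its methods are standard, and we claim no novelty for it.

\paragraph{Values of \(\zeta-a\) and of linear combinations.}
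Landau~\cite{BLL} found the main term of \(N_{\zeta-a}(t)\), with error
\(O(\log t)\). Selberg~\cite{Selberg92} and Tsang~\cite{Tsang} studied
the distribution of \(\log|\zeta-a|\), and Selberg also treated the
modulus of a linear combination. The modulus depends only on the values
of the \(L_j\) at one point. Through Littlewood's lemma its mean gives
first-order counts of zeros, as in the work of Ha--Lee~\cite{HaLee} and
Lamzouri--Lee~\cite{LL}. Theorem~\ref{thm:poly} concerns the fluctuation
of the count about its main term. We know of no earlier limit law for
these fluctuations.

\paragraph{The derivative.}
Berndt~\cite{Berndt} obtained the main term of \(N_{\zeta'}(t)\). Under RH,
Ge~\cite{Ge} bounded the error by \(O(\log t/\log\log t)\).
Hejhal~\cite{Hejhal} proved under RH that
\(\log|\zeta'(1/2+it)/\log t|\) is asymptotically normal with variance
\(n/2\), the same as for \(\log|\zeta|\). Theorem~\ref{thm:der} shows that
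the argument of \(\zeta'\) has the larger limiting variance
\((1/2+\kappa)n\). The Gaussian limit of \(\zeta'/\zeta\) at a single
point near the line appears in Lester~\cite{Lester}.

\paragraph{Windings of random paths.}
Integrals like \(\int\mathbf1_{\{B>0\}}\,dW\) occur in the theory of big
and small windings of planar Brownian motion; see
Pitman--Yor~\cite{PY}. Buckley--Feldheim~\cite{BF} proved a variance
formula and a central limit theorem for the winding of a stationary
complex Gaussian process. Our \(\kappa\) is such a winding variance, for
the covariance \(\operatorname{sech}^2(x/2)\). The expansion of a logarithm
into polynomials follows Sodin--Tsirelson~\cite{ST}, and the diagram
estimate in Section~\ref{sec:der} is that of Breuer--Major~\cite{BM}.

\section{The logarithmic derivative along the ray}\label{sec:ray}

For \(s=\frac12+\delta+it\) with \(\delta>0\), write
\[
 x=\log(1/\delta),\qquad \lambda=\delta\log T,\qquad
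 f_j(s)=-2\delta\frac{L_j'}{L_j}(s),\qquad \log L_j(s)=u_j+iv_j ,
\]
and \(Z=(u,v)\in\R^{2J}\). Then \(\partial_x\log L_j=f_j/2\) and
\(\partial_tu=-\partial_\sigma v\). The dyadic pieces of the ray are
described by
\[
 \delta_k=2^{-k},\qquad s_k(t)=\tfrac12+\delta_k+it,\qquad
 I_k=[\tfrac12+\delta_{k+1},\tfrac12+\delta_k].
\]
Choose integers \(k_0<k_1<k_2<k_3\) so that \(x_i=k_i\log2\) satisfy, up
to \(O(1)\),
\[
 x_0=\tfrac1{100}\log n,\qquad x_1=(\log n)^2,\qquad
 x_2=n-(\log n)^2,\qquad x_3=n-\tfrac1{10}\log n .
\]
Put \(\sigma_i=\frac12+\delta_{k_i}\). We call \(k\) \emph{inner} if
\(k_1\le k<k_2\). A quantity is \emph{negligible} if its ratio to
\(\sqrt n\) tends to zero in probability.

The norm of \(L^q(\PT)\) is \(\|\cdot\|_q\), with \(q\) fixed. Constants
may depend on the characters, on \(P\), and on fixed exponents \(q,A\).
The proofs in this section are unchanged if the endpoints of \([T,2T]\)
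move by a bounded amount, and we use this without comment.

\subsection{Short polynomials}

Let \(L=L(\cdot,\chi)\) be one of the \(L_j\). Put
\(\Lambda_y(m)=\Lambda(m)\min\{1,\log(y^2/m)/\log y\}\) and
\(\cD_y(s)=\sum_{m\le y^2}\Lambda_y(m)\chi(m)m^{-s}\).

\begin{lemma}\label{lem:approx}
For \(0<\delta\le3\) and \(e^{2/\delta}\le y\le T\),
\[
 \frac{L'}L(s)=-\cD_y(s)+O\bigl(y^{-\delta}(\log T+|\cD_y(s)|)+y^{-1/2}\bigr).
\]
\end{lemma}

\begin{proof}
Selberg's identity \cite[Theorem~14.20]{Titchmarsh}, whose proof applies
to \(L\), gives
\[
 \frac{L'}L(s)=-\cD_y(s)+\frac1{\log y}\sum_\rho
 \frac{y^{\rho-s}-y^{2(\rho-s)}}{(s-\rho)^2}+O(y^{-1/2}).
\]
Here \(\rho\) runs over the zeros on the critical line. The error
contains the pole and the zeros with \(\Rea\rho\le0\). The Hadamard
product gives
\begin{equation}\label{eq:hadamard}
 \sum_\rho\frac{\delta}{|s-\rho|^2}=\Rea\frac{L'}L(s)+O(\log T).
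\end{equation}
The term involving the zeros is therefore at most
\(y^{-\delta}(|L'/L(s)|+O(\log T))\). As \(y^{-\delta}\le e^{-2}\), the
multiple of \(|L'/L|\) can be absorbed.
\end{proof}

For \(\cD(t)=\sum_{p^j\le Y}b(p^j)p^{-ijt}\), let \(\cD^*\) result from
replacing the \(p^{-it}\) by independent uniform points of the unit
circle. Hoeffding's inequality gives
\begin{equation}\label{eq:hoeff}
 \E|\cD^*|^{2\ell}\le(C\ell V)^\ell,\qquad
 V=\sum_p\Bigl(\sum_j|b(p^j)|\Bigr)^2 .
\end{equation}
Consider a product \(\mathcal P\) of \(\ell\) such polynomials or their
conjugates, each with \(\sum|b|\le Y\). Its nonzero frequencies are
\(\gg Y^{-\ell}\) in modulus, and its coefficients have absolute sum at
most \(Y^\ell\). Hence
\begin{equation}\label{eq:transfer}
 \ET\mathcal P=\E\mathcal P^*+O(T^{-1/2})\qquad\text{if }Y^{4\ell}\le T .
\end{equation}

For \(2\delta\cD_y\) we have \(V\ll1\). With \(y=T^{1/\sqrt\lambda}\),
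formula \eqref{eq:transfer} applies for \(\ell\le\sqrt\lambda/8\), and
\(y^{-\delta}=e^{-\sqrt\lambda}\). Thus, for
\(n^{1/20}/\log T\le\delta\le3\),
\begin{equation}\label{eq:fmoment}
 \|f_j(s)\|_q\ll1,\qquad
 \|f_j(s)-2\delta\cD_y(s)\|_q\ll e^{-c\sqrt\lambda}.
\end{equation}
The mean value inequality on discs then gives, for \(k_0\le k\le k_3\),
\begin{equation}\label{eq:Omega}
 \|\Omega_k\|_q\ll1,\qquad
 \Omega_k(t)=\max_j\ \sup_{|z-s_k(t)|\le0.9\delta_k}
 \delta_k\Bigl|\frac{L_j'}{L_j}(z)\Bigr| .
\end{equation}
Cauchy's formula bounds higher derivatives in terms of \(\Omega_k\).
Integrating \eqref{eq:fmoment} gives, for \(0\le x\le x_3\) and
\(0<h\le1\),
\begin{equation}\label{eq:increment}
 \|Z(s)\|_q\ll1+x,\qquad \|Z(s+ih)-Z(s)\|_q\ll(h/\delta)^{1/2}.
\end{equation}
For the second bound, integrate vertically if \(h\le\delta\). Otherwise
move to distance \(h\) from the critical line, then up, then back; this
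costs \(O(1+\log(h/\delta))\).

\subsection{The Gaussian field}

Let \(\gf_1,\dots,\gf_J\) be independent centered complex Gaussian fields
on \(\Rea z>1/2\) with
\begin{equation}\label{eq:cov}
 \E\,\gf_j(z)\gf_j(z')=0,\qquad
 \E\,\gf_j(z)\overline{\gf_j(z')}=\frac{4\delta\delta'}{(z+\bar z'-1)^2},
\end{equation}
where \(\delta=\Rea z-\frac12\) and \(\delta'=\Rea z'-\frac12\). Each
\(\gf_j/\delta\) is analytic. The law is invariant under vertical
translations and under dilations about \(1/2\). Along the ray the
covariance is \(\varrho(x-x')\), where
\(\varrho(x)=\operatorname{sech}^2(x/2)\).

\begin{lemma}\label{lem:gauss}
Each fixed mixed moment of the quantities
\(\delta^\nu\partial_t^\nu f_j(\frac12+\delta+it)\), \(\nu\le2\), and their
conjugates, taken at any points with \(x_1\le x\le x_2\), equals the
corresponding moment for the \(\gf_j\) up to \(O(n^{-A})\), for every
fixed \(A\).

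Consequently, for any finite set of such points with \(x/n\to r\), the
vectors \(Z/\sqrt{n/2}\) converge jointly in law to \((B_r,W_r)\).
\end{lemma}

\begin{proof}
By Cauchy's formula it suffices to treat \(\nu=0\) at points \(z+it\)
with \(|\Ima z|\le1/2\) and \(x_1-1\le x\le x_2+1\). Apply
Lemma~\ref{lem:approx} with the single value
\(y=\exp(e^{(n+x_2)/2})\). Then \(\delta\log y\gg\exp(\frac12(\log n)^2)\),
so the approximation errors are \(O(n^{-A})\). Now use
\eqref{eq:transfer}.

In the model, \(2\delta\cD_y^*\) is a sum of independent centered terms of
size \(O(\delta p^{-1/2}\log p)\). Cumulants of order at least three are
therefore \(O(e^{-3x_1})\). The mean of a product of two unconjugated
factors vanishes. Put \(w=z+\bar z'\). The remaining covariances are
\[
 4\delta\delta'\sum_p\frac{\chi_j(p)\overline{\chi_{j'}(p)}(\log p)^2}{p^{w}}
 +O(n^{-A})
 =\frac{4\delta\delta'\,\mathbf1_{j=j'}}{(w-1)^2}+O(n^{-A}),
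\]
because Dirichlet \(L\)-functions have no zeros on \(\Rea w=1\). This
proves the first assertion.

For the second, \(\log L_j\) at \(x\) equals \(\frac12\int_{x_1}^xf_j\)
plus a term that is negligible by \eqref{eq:increment}. Since
\(\int_\R\varrho=4\), the corresponding Gaussian integrals have
covariance \(\min(x,x')-x_1+O(1)\). The method of moments completes the
proof.
\end{proof}

\subsection{Small values}

\begin{lemma}\label{lem:ball}
Fix \(A\ge1\).
\begin{enumerate}
\item[\textup{(a)}] Let \(x_0\le x\le x_2\). Any ball of radius
\(\eps\ge n^{-A}\) contains \(Z(s)\) with probability \(O(\eps^{2J})\).
For fixed nonzero \(b\in\mathbb Z^J\) and any \(H\ge1\), we have
\(\PT\{|b\cdot u(s)|\le H\}\ll H/\sqrt x\).
\item[\textup{(b)}] Let \(x_0\le x\le x_3\) and
\(\eps\ge\max\{n^{-A},\lambda^{-1/5}\}\). Then
\(\PT\{|f_j(s)|\le\eps\}\ll\eps^2\).
\end{enumerate}
\end{lemma}

\begin{proof}
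Esseen's inequality bounds the mass that a probability measure \(\mu\) on
\(\R^d\) gives to an \(\eps\)-ball by
\(C_d\eps^d\int_{|\xi|\le1/\eps}|\widehat\mu(\xi)|\,d\xi\). It is thus
enough to prove
\[
 |\ET e^{i\xi\cdot Z}|\le e^{-cx|\xi|^2}+O(e^{-c\sqrt\lambda}),\qquad
 |\ET e^{i\xi\cdot f_j}|\le e^{-c|\xi|^2}+O(e^{-c\sqrt\lambda}),
\]
for \(|\xi|\le n^A\) in (a) and \(|\xi|\le\min\{n^A,\lambda^{1/5}\}\)
in (b).

Take \(y=T^{1/\sqrt\lambda}\). Replace \(f_j\) by \(2\delta\cD_y\), and
\(\log L_j\) by the integral of \(\cD_y\) along the ray. Each replacement
costs \(O(e^{-c\sqrt\lambda})\) in \(L^1\), by \eqref{eq:fmoment} and
Lemma~\ref{lem:approx}; in (a) we use that \(\sqrt\lambda\) exceeds every
power of \(n\). The phase is now the real part of a polynomial \(\cD\)
with \(V\ll n|\xi|^2\) in (a) and \(V\ll|\xi|^2\) in (b). In both cases
\(V=o(\ell)\) for \(\ell=\lfloor\sqrt\lambda/16\rfloor\).

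Expand the exponential to order \(2\ell\). By \eqref{eq:hoeff} and
\eqref{eq:transfer}, its mean equals the model mean up to
\(O(e^{-\ell})\). The model mean is a product over primes. For
\(p>n^{3A}\) the phase at \(p\) has modulus at most \(1/2\), so the factor
at \(p\) has modulus at most \(\exp(-c|b(p)|^2)\), where \(b(p)\) is the
coefficient in \(\cD\). In (a), Mertens' theorem in progressions gives
\[
 \sum_{n^{3A}<p\le e^{1/\delta}}|b(p)|^2
 \gg|\xi|^2\bigl(x-O(\log\log n)\bigr)\gg x|\xi|^2 .
\]
In (b), the primes in \((e^{1/\delta},e^{2/\delta}]\) give a sum
\(\gg|\xi|^2\).
\end{proof}

Define the smooth maximum of the monomials by
\[
 \phi(u)=\tfrac12\log\sum_{\alpha\in\cA}|c_\alpha|^2e^{2\alpha\cdot u}.
\]
Its derivatives of each positive order are bounded. As \(\tau\to\infty\),
\(\nabla\phi(\tau w)\to\alpha(w)\) locally uniformly on the set where the
maximizer is unique.

\begin{lemma}\label{lem:sublevel}
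There is a constant \(A_1\) such that, for \(F=P(L_1,\dots,L_J)\) and
\(x_0\le x\le x_2\),
\[
 \PT\{|F(s)|e^{-\phi(u(s))}\le n^{-A_1}\}\ll n^{-3}.
\]
In particular \(F\) is not identically zero.
\end{lemma}

\begin{proof}
We have \(Fe^{-\phi(u)}=\Psi(Z)=\sum_\alpha b_\alpha(u)e^{i\alpha\cdot v}\),
where \(\sum|b_\alpha|^2=1\) and \(\Psi\) is Lipschitz. Choose
\(w\in\mathbb Z^J\) with the numbers \(\alpha\cdot w\) distinct. On each
circle \(v+\theta w\), the function \(\Psi\) is a trigonometric
polynomial of bounded degree with coefficient norm one. Factoring it shows
that \(|\Psi|\le\eps\) on a set of \(\theta\) of measure \(O(\eps^c)\).
Hence, uniformly in \(u\), the same bound holds for
\(v\in[0,2\pi]^J\).

By \eqref{eq:increment}, \(|Z|\le n^2\) outside a set of probability
\(O(n^{-3})\). Put \(\eps=n^{-A_1}\). The grid cubes of side \(\eps\) that
meet \(\{|Z|\le n^2,\ |\Psi|\le\eps\}\) lie in
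\(\{|Z|\le2n^2,\ |\Psi|\le C\eps\}\), so their total volume is
\(O(n^{4J}\eps^c)\). By Lemma~\ref{lem:ball}(a), each cube has
probability at most a constant times its volume. Take \(A_1\) large.
\end{proof}

\section{Cancellation between scales}\label{sec:cancel}

For functions on \(\R\), put \(\|g\|^2=T^{-1}\int_\R|g|^2\) and
\(\Delta_hg(t)=g(t+h)-g(t)\).

\begin{lemma}[Almost orthogonality]\label{lem:orth}
Let \(G_k\) be finitely many compactly supported Lipschitz functions with
\begin{gather}
 \|\Delta_hG_k\|\le E_k\delta_k\qquad(0<h\le\delta_k),\label{eq:small}\\
 \|\Delta_hG_k\|\le K_k(h\delta_k)^{1/2},\qquad
 \|\Delta_hG_k'\|\le K_k(h/\delta_k)^{1/2}\qquad(h>0).\label{eq:regular}
\end{gather}
Then
\[
 \Bigl\|\sum_kG_k'\Bigr\|\ll
 \Bigl(\sum_kE_k^2\Bigr)^{1/6}\Bigl(\sum_kK_k^2\Bigr)^{1/3}.
\]
\end{lemma}

\begin{proof}
Let \(\Pi_j\) be the Fourier projection to \(2^j\le|\xi|<2^{j+1}\), and
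take \(h=2^{-j}\). Since \(|e^{ih\xi}-1|\asymp1\) on this band,
\[
 \|\Pi_jG_k'\|\ll\min\{\|\Delta_hG_k'\|,\ 2^j\|\Delta_hG_k\|\}.
\]
Write \(j=k+m\). By \eqref{eq:regular} this is \(O(2^{-|m|/2}K_k)\). By
\eqref{eq:small}, together with the triangle inequality when \(m<0\), it
is also \(O(2^{|m|}E_k)\). For fixed \(m\) the functions
\(\Pi_{k+m}G_k'\) are orthogonal. With \(E^2=\sum E_k^2\) and
\(K^2=\sum K_k^2\), we obtain
\[
 \Bigl\|\sum_kG_k'\Bigr\|\ll\sum_{m\in\mathbb Z}
 \min\{2^{|m|}E,\ 2^{-|m|/2}K\}\ll E^{1/3}K^{2/3}.\qedhere
\]
\end{proof}

We next verify \eqref{eq:regular} for logarithms of analytic functions.
Say that a real function \(R(s)\) has \emph{complexity at most \(M\) at
\((k,\tau)\)} if, for \(\sigma\in I_k\) and \(|t-\tau|\le\delta_k/10\),
\[
 R(s)=\sum_\rho\log\frac{|s-\rho|}{\delta_k}+R_0(s),\qquad
 |\partial_t^\nu R_0|\le M\delta_k^{-\nu}\quad(\nu=0,1,2),
\]
where there are at most \(M\) points \(\rho\), all within \(\delta_k\) of
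\(s_k(\tau)\). In that case \(G(t)=\int_{I_k}R(\sigma+it)\,d\sigma\) is
Lipschitz on the same range of \(t\), and there
\begin{equation}\label{eq:local}
 \delta_k^{-1}\int_{I_k}|R|^4\,d\sigma\ll M^4,\qquad
 |G|\ll M\delta_k,\qquad
 \sup|G'|+\text{(total variation of \(G'\))}\ll M .
\end{equation}
Indeed, the contribution of \(\rho\) to \(G'\) is the signed angle that
the segment \(I_k+it\) subtends at \(\rho\). As a function of \(t\), this
angle is bounded and has bounded variation.

\begin{lemma}\label{lem:jensen}
Let \(M\ge1\), and let \(g\) be analytic on
\(|z-s_k(\tau)|\le0.9\delta_k\). Suppose that \(|g|\le e^M\) there and
that \(|g(s_k(\tau))|\ge e^{-M}\). Then \(\log|g|\) has complexity
\(O(M)\) at \((k,\tau)\).
\end{lemma}

\begin{proof}
By Jensen's formula, \(g\) has \(O(M)\) zeros in the concentric disc of
radius \(0.8\delta_k\). Divide by their Blaschke product for that disc.
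The quotient has no zeros, is at most \(e^M\) in modulus, and is at least
\(e^{-M}\) at the center. By Harnack's inequality its log-modulus is
\(O(M)\) within radius \(0.7\delta_k\). So \(R_0\) is harmonic and
\(O(M)\) on that disc. The derivative bounds follow within radius
\(0.6\delta_k\), which covers the rectangle.
\end{proof}

We have no useful bound for the complexity at rare heights. The next
lemma removes those heights without losing the fact that the winding is a
derivative.

\begin{lemma}[Removing bad heights]\label{lem:cut}
Let \(k\ge1\) and \(H\ge1\). Suppose that \(R\) has complexity at most
\(M(\tau)\) at \((k,\tau)\) for \(\tau\in[T-1,2T+1]\), where \(M\) is
measurable. Let \(G=\int_{I_k}R\,d\sigma\). There is a smooth
\(\psi\colon\R\to[0,1]\), supported in \([T-1,2T+1]\), such that:
\begin{enumerate}
\item[\textup{(a)}] \(\psi G\) satisfies \eqref{eq:regular} with
\(K_k\ll\|\min(M,H)\|_2\);
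\item[\textup{(b)}] \(|G|\ll H\delta_k\) on the support of \(\psi\), and
\[
 \frac1{T\delta_k}\int_\R\int_{I_k}\psi|R|^4\,d\sigma\,dt\ll\|\min(M,H)\|_4^4;
\]
\item[\textup{(c)}] \(\psi=1\) near \(t\) for all \(t\in[T,2T]\) outside a
set of probability \(O(\PT\{M>H\})\).
\end{enumerate}
\end{lemma}

\begin{proof}
Write \(\delta=\delta_k\). Tile \(\R\) by intervals \(U\) of length
\(\delta/20\). Take a smooth partition of unity \((\psi_U)\) at this
scale, with \(\psi_U\) supported in the tripled interval \(3U\). Put
\(M_U=\inf_UM\). Keep \(U\) if \(3U\) meets \([T,2T]\) and \(M_U\le H\),
and let \(\psi\) be the sum of the \(\psi_U\) that are kept. If \(3U\)
meets \([T,2T]\) and \(U\) is discarded, then \(M>H\) throughout \(U\).
This gives (c).

For a kept \(U\), the bounds \eqref{eq:local} hold on \(3U\) with
\(M_U\), and \(M_U\le\min(M,H)\) on \(U\). This gives (b). Moreover
\((\psi_UG)'\) has supremum and total variation \(O(M_U)\), whence
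\[
 \int|\Delta_h(\psi_UG)'|^2\ll M_U^2h,\qquad
 \int|\Delta_h(\psi_UG)|^2\ll M_U^2\delta\min(h,\delta)^2 .
\]
For fixed \(h\), the supports of these differences have bounded overlap
as \(U\) varies. Since \(\delta\sum_UM_U^2\ll\int\min(M,H)^2\), summation
gives (a).
\end{proof}

\section{The two ends of the ray}\label{sec:ends}

We use Backlund's lemma \cite[\S9.4]{Titchmarsh} in the following form.
Let \(g\) be analytic with \(|g|\le e^M|g(z_0)|\) on \(|z-z_0|\le r_2\),
and nonzero on the horizontal segment from \(z_0\) to \(z_0-r_1\), where
\(r_1<r_2\). Then \(\arg g\) changes by \(O(1+M/\log(r_2/r_1))\) along
that segment.

\begin{lemma}\label{lem:ends}
Let \(L\) be one of the \(L_j\), and let \(F=P(L_1,\dots,L_J)\). Then
\begin{equation}\label{eq:L1}
 \ET\int_{1/2}^{\sigma_2}\Bigl|\frac{L'}L(\sigma+it)\Bigr|\,d\sigma\ll n^{1/10}.
\end{equation}
The following parts of the integral \eqref{eq:X} are negligible:
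\begin{enumerate}
\item[\textup{(a)}] the range \(\sigma\ge\sigma_0\), for each of \(F\),
\(L\) and \(L'\);
\item[\textup{(b)}] the range \(1/2\le\sigma\le\sigma_2\), for \(F\);
\item[\textup{(c)}] the range \(1/2\le\sigma\le\sigma_3\), for \(L'\).
\end{enumerate}
\end{lemma}

\begin{proof}
Put \(\delta_*=\delta_{k_3}\) and \(s_*=\sigma_3+it\), so that
\(\delta_*\log T\asymp n^{1/10}\). By \eqref{eq:fmoment}, the range
\([\sigma_3,\sigma_2]\) contributes \(O((\log n)^2)\) to \eqref{eq:L1}.
For \(1/2<\sigma\le\sigma_3\), the partial fraction formula gives
\[
 \Bigl|\frac{L'}L(s)-\frac{L'}L(s_*)\Bigr|
 \le\sum_\rho\frac{\delta_*}{|s-\rho||s_*-\rho|}+O(1).
\]
The integral of one summand over \(1/2<\sigma\le\sigma_3\) and \(t\in\R\)
is \(O(\delta_*)\). There are \(O(T\log T)\) zeros with
\(|\Ima\rho|\le3T\), and the others contribute \(O(1)\) to the sum. This
proves \eqref{eq:L1}.

(a) Let \(g\) be the function in question, multiplied by
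\(a_{m_0}^{-1}m_0^s\). Fix \(\sigma^*\ge2\) such that \(|g-1|\le1/2\) for
\(\sigma\ge\sigma^*\). Write \(\delta=\delta_{k_0}\), and consider the disc
with center \(\sigma^*+it\) and radius \(\sigma^*-\frac12-\delta/2\). On
this disc \(\log|g|\le C(1+S)\), where \(S\) is the largest of the suprema
of the \(|L_j'/L_j|\) on it. The mean value inequality and
\eqref{eq:fmoment} give \(\|S\|_2\ll\delta^{-3/2}\). Backlund's lemma now
bounds the mean absolute change of argument by
\(O(\delta^{-5/2})=O(n^{1/40})\).

(b) By Lemma~\ref{lem:gauss}, with probability \(1-o(1)\) one of the
numbers \(\alpha\cdot u(\sigma_2+it)\) exceeds all the others by
\(n^{1/4}\). By \eqref{eq:L1}, with probability \(1-o(1)\) each
\(\log L_j\) varies by at most \(n^{1/5}\) on the segment. On both events,
\(F=c_\alpha L_1^{\alpha_1}\cdots L_J^{\alpha_J}(1+o(1))\) throughout the
segment. Its argument then changes by \(O(n^{1/5})\).

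(c) Apply \(|(1+w)e^{-w}|\le e^{|w|^2/2}\) in the Hadamard product, with
\(w=(z-s_*)/(s_*-\rho)\). Write \(f=-2\delta L'/L\). Stirling's formula
and \eqref{eq:hadamard} give
\[
 \log|L(z)/L(s_*)|\le C\bigl(n^{1/10}+|f(s_*)|\bigr)
 \qquad(|z-s_*|\le3\delta_*).
\]
We have \(|L'(s_*)|=|L(s_*)f(s_*)|/(2\delta_*)\). By Cauchy's estimate,
\[
 \log|L'(z)/L'(s_*)|\le C\bigl(n^{1/10}+|f(s_*)|\bigr)+\log(1/|f(s_*)|)
 \qquad(|z-s_*|\le2\delta_*).
\]
The right side is negligible by \eqref{eq:fmoment} and
Lemma~\ref{lem:ball}(b). Apply Backlund's lemma.
\end{proof}

From now on \(H=n^{1/100}\), and \(\omega\) is a smooth function with
bounded derivatives, equal to \(1\) on \([T,2T]\) and supported in
\([T-1,2T+1]\).

\section{Polynomials in \(L\)-functions}\label{sec:poly}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
\emph{Replacing \(\log|F|\) by the smooth maximum.}
Put \(R=\log|F|-\phi(u)\) and \(G_k=\int_{I_k}R\,d\sigma\). Apply
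Lemma~\ref{lem:jensen} to \(g=Fe^{-\phi(u(s_k(\tau)))}\), which is
\(O(e^{C\Omega_k(\tau)})\) on the disc. The remaining term
\(\phi(u)-\phi(u(s_k(\tau)))\) is smooth. It follows that \(R\) has
complexity at most
\[
 M_k(\tau)=C\Bigl(1+\Omega_k(\tau)^2
 +\log^+\frac{e^{\phi(u(s_k(\tau)))}}{|F(s_k(\tau))|}\Bigr).
\]
By \eqref{eq:Omega} and Lemma~\ref{lem:sublevel},
\(\PT\{M_k>H\}\ll n^{-3}\) for \(k_0\le k<k_2\). So, with probability
\(1-o(1)\), the scales \(k_0\le k<k_1\) contribute \(O(H(\log n)^2)\) to
\(X_F\). This is negligible.

For inner \(k\), take \(\psi_k\) from Lemma~\ref{lem:cut}. Then
\(\psi_kG_k\) satisfies \eqref{eq:regular} with \(K_k\ll H\). Suppose
that \(\Omega_k(t)\le\sqrt H\) and that
\(|(\alpha-\alpha')\cdot u(s_k(t))|>H\) for all distinct
\(\alpha,\alpha'\in\cA\). Then a single monomial dominates on \(I_k+it\),
and \(R=O(e^{-H/2})\) there. By \eqref{eq:Omega} and
Lemma~\ref{lem:ball}(a), these conditions fail with probability
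\(O(H/\sqrt k)\). Lemma~\ref{lem:cut}(b) therefore gives
\[
 \|\psi_kG_k\|^2\ll\delta_k^2H^3k^{-1/2}.
\]
Thus \eqref{eq:small} holds with \(\sum E_k^2\ll H^3\sqrt n\), while
\(\sum K_k^2\ll H^2n\). Lemma~\ref{lem:orth} yields
\[
 \Bigl\|\sum_{k\text{ inner}}(\psi_kG_k)'\Bigr\|\ll H^{7/6}n^{5/12}=o(\sqrt n).
\]
By Lemma~\ref{lem:cut}(c), the cutoffs can be omitted outside a set of
probability \(O(n^{-2})\). Together with Lemma~\ref{lem:ends}, this proves
\begin{equation}\label{eq:reduced}
 X_F=\int_{\sigma_2}^{\sigma_1}\nabla\phi(u)\cdot\partial_tu\,d\sigma
 +\text{negligible}.
\end{equation}

\emph{Passing to a Riemann sum.}
Fix an integer \(Q\ge3\). For \(0\le i\le Q\), put
\(\ell_i=k_1+\lfloor i(k_2-k_1)/Q\rfloor\), and let \(u^{(i)},v^{(i)}\) be
the values of \(u,v\) at \(s_{\ell_i}(t)\). Set
\[
 \beta_0=\beta_1=0,\qquad \beta_i(t)=\nabla\phi(u^{(i-1)})\quad(2\le i<Q).
\]
For \(\ell_i\le k<\ell_{i+1}\), define
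\(\Gamma_k=\int_{I_k}(\phi(u)-\beta_i\cdot u)\,d\sigma\). Then
\begin{equation}\label{eq:Gamma}
 \Gamma_k'=\int_{I_k}(\nabla\phi(u)-\beta_i)\cdot\partial_tu\,d\sigma
 -\beta_i'\cdot\int_{I_k}u\,d\sigma .
\end{equation}
The vector \(\beta_i\) is bounded, and it varies slowly because it is
evaluated one block earlier. Precisely, \eqref{eq:Omega} gives
\(\|\partial_t^\nu\beta_i\|_q\ll(\eta/\delta_k)^\nu\) for \(\nu=1,2\),
with \(\eta=e^{-cn/Q}\). The last term of \eqref{eq:Gamma} thus has norm
\(O(n\eta)\). Put
\[
 e_k=\delta_k^{-1}\int_{I_k}\|\nabla\phi(u)-\beta_i\|_4\,d\sigma\ll1 .
\]
From \eqref{eq:Omega} and \eqref{eq:increment} we obtain
\begin{gather*}
 \|\Gamma_k\|_2\ll n\delta_k,\qquad
 \|\Gamma_k'\|_2\ll e_k+n\eta,\qquad
 \|\Gamma_k''\|_2\ll\delta_k^{-1},\\
 \|\Delta_h\Gamma_k\|_2\ll\delta_k\bigl((h/\delta_k)^{1/2}
 +n\min(1,h\eta/\delta_k)\bigr)\ll(h\delta_k)^{1/2}\qquad(0<h\le1).
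\end{gather*}
Here \(T\) is large in terms of \(Q\), and the constants do not depend on
\(Q\). For inner \(k\) we also have \(n\delta_k\le\delta_k^{1/2}\), which
handles \(h>1\) and the derivatives of \(\omega\). Hence
\(\omega\Gamma_k\) satisfies the hypotheses of Lemma~\ref{lem:orth} with
\(K_k\ll1\) and \(E_k\ll e_k+o(1)\).

Lemma~\ref{lem:gauss} and dominated convergence give
\[
 \limsup_{T\to\infty}\frac1n\sum_ke_k^2\ll\eps_Q:=\frac1Q+\int_{2/Q}^1
 \Pp\{\alpha(B_r)\ne\alpha(B_{(\lfloor Qr\rfloor-1)/Q})\}^{1/2}\,dr .
\]
For each \(r>0\), the function \(\alpha\) is almost surely constant near
\(B_r\). So \(\eps_Q\to0\) as \(Q\to\infty\). Now sum \eqref{eq:Gamma}
over \(k\) and use \(\partial_tu=-\partial_\sigma v\). By
Lemma~\ref{lem:orth}, for large \(T\),
\[
 \Bigl\|\int_{\sigma_2}^{\sigma_1}\nabla\phi(u)\cdot\partial_tu\,d\sigma
 -\sum_{i=2}^{Q-1}\beta_i\cdot(v^{(i+1)}-v^{(i)})\Bigr\|_2
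 \ll\eps_Q^{1/6}\sqrt n .
\]

\emph{The limit.}
By Lemma~\ref{lem:gauss}, the last sum divided by \(\sqrt{n/2}\)
converges in law to
\[
 \sum_{i=2}^{Q-1}\alpha(B_{(i-1)/Q})\cdot(W_{(i+1)/Q}-W_{i/Q}).
\]
By the It\^o isometry, this tends in \(L^2\) to
\(\int_0^1\alpha(B_r)\cdot dW_r\) as \(Q\to\infty\). With
\eqref{eq:reduced}, this proves the convergence in \eqref{eq:main}. All
approximations hold simultaneously for finitely many polynomials, so the
convergence is joint.

Given \(B\), the limit is centered normal with variance
\(V=\int_0^1|\alpha(B_r)|^2dr\). If the vertices have equal length, \(V\)
is constant. Otherwise \(V\) is not constant. Indeed, for each vertex the
set of \(w\) selecting it is a nonempty open cone, and with positive
probability \(B\) spends any prescribed proportion less than one of its
time there. The fourth moment \(3\E V^2\) then exceeds \(3(\E V)^2\), so
the limit is not normal.
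\end{proof}

\section{The derivative}\label{sec:der}

\begin{proof}[Proof of Theorem~\ref{thm:der}]
Take \(J=1\) and drop the index \(j\). By \eqref{eq:X},
\[
 X_{L'}-X_L=\int_{1/2}^\infty\partial_t\log|f|\,d\sigma .
\]
Lemma~\ref{lem:jensen}, applied to \(\delta_kL'/L\), shows that
\(\log|f|\) has complexity at most
\[
 M_k(\tau)=C\bigl(1+\Omega_k(\tau)+\log^+(1/|f(s_k(\tau))|)\bigr).
\]
By \eqref{eq:Omega} and Lemma~\ref{lem:ball}(b),
\[
 \sum_{k_0\le k<k_3}\PT\{M_k>H\}\ll
 \sum_{k_0\le k<k_3}\bigl(n^{-3}+(\delta_k\log T)^{-2/5}\bigr)=o(1).
\]
The \(O((\log n)^2)\) scales in this range that are not inner are
therefore negligible. With Lemma~\ref{lem:ends} and \eqref{eq:increment},
we obtain, up to negligible terms,
\begin{equation}\label{eq:der-reduced}
 X_L=\frac12\int_{x_1}^{x_2}\Ima f\,dx,\qquad
 X_{L'}-X_L=\sum_{k\text{ inner}}G_k',\qquad
 G_k=\int_{I_k}\log|f|\,d\sigma .
\end{equation}
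For inner \(k\), Lemma~\ref{lem:ball}(b) gives
\(\PT\{\log(1/|f|)>w\}\ll e^{-2w}+n^{-4}\). Hence
\(\|\min(M_k,H)\|_4\ll1\). Take \(\psi_k\) from Lemma~\ref{lem:cut}. Then
\(\psi_kG_k\) satisfies \eqref{eq:regular} with \(K_k\ll1\).

\emph{Polynomial approximation.}
Let \(\mathsf L_m\) be the Laguerre polynomials. We use two standard
facts. If \(\xi,\xi'\) are jointly circular standard complex Gaussian
variables, then
\begin{gather}
 \log|\xi|=-\frac\gamma2-\sum_{m\ge1}\frac{\mathsf L_m(|\xi|^2)}{2m}
 \quad\text{in }L^2,\notag\\
 \E\,\mathsf L_m(|\xi|^2)\mathsf L_{m'}(|\xi'|^2)
 =\mathbf1_{m=m'}\,|\E\,\xi\overline{\xi'}|^{2m},\label{eq:laguerre}
\end{gather}
where \(\gamma\) is Euler's constant. Let \(\Theta_D(\xi)\) be this series
truncated at \(m\le D\), and put
\(G_k^D=\int_{I_k}\Theta_D(f)\,d\sigma\). We keep \(D\) fixed and take
\(T\) large in terms of \(D\). Implied constants are independent of \(D\)
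unless indicated.

For two points of the field \(\gf\) whose heights differ by \(h\),
formula \eqref{eq:cov} shows that the covariance in \eqref{eq:laguerre}
with \(m=m'\) is
\begin{equation}\label{eq:mcov}
 \varrho(x-x')^{2m}\Bigl(1+\frac{h^2}{(\delta+\delta')^2}\Bigr)^{-2m}.
\end{equation}
Differentiate \(2\nu\) times at \(h=0\), and use
\(\int\varrho^{2m}\ll m^{-1/2}\). This gives
\[
 \E\Bigl|\partial_t^\nu\int_{I_k}\mathsf L_m(|\gf|^2)\,d\sigma\Bigr|^2
 \ll\delta_k^{2-2\nu}m^{\nu-1/2}\qquad(\nu=0,1,2).
\]
Terms with different \(m\) are orthogonal. By Lemma~\ref{lem:gauss}, for
\(1\le D_1\le D\),
\begin{gather*}
 \|G_k^{D_1}\|_2\ll\delta_k,\qquad \|(G_k^{D_1})'\|_2\ll1,\\
 \|(G_k^{D_1})''\|_2\ll D_1^{1/4}\delta_k^{-1},\qquad
 \|(G_k^D-G_k^{D_1})'\|_2\ll D_1^{-1/4}.
\end{gather*}
For \(h\le\delta_k\), split at
\(D_1=\min\{D,\lfloor\delta_k^2/h^2\rfloor\}\). For \(h>\delta_k\), use
the first two bounds. It follows that \(\omega G_k^D\) satisfies
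\eqref{eq:regular} with \(K_k\ll1\), uniformly in \(D\).

We next check \eqref{eq:small} for \(\psi_kG_k-\omega G_k^D\). Put
\(R_D(\xi)=\log|\xi|-\Theta_D(\xi)\). By Lemma~\ref{lem:cut}(b) and
\eqref{eq:fmoment}, the fourth moment of \(R_D(f)\) with respect to
\(\psi_k\,d\sigma\,dt/(T\delta_k)\) is \(O_D(1)\). By
Lemma~\ref{lem:gauss}, \(f\) tends in law to a standard complex Gaussian
\(\xi\), uniformly over inner scales. Apply this to the bounded continuous
function \(\min(R_D^2,U)\), and then let \(U\to\infty\). The
Cauchy--Schwarz inequality gives, for large \(T\),
\[
 \|\psi_k(G_k-G_k^D)\|^2\ll\delta_k^2\bigl(\E R_D(\xi)^2+o(1)\bigr)
 \ll\delta_k^2/D .
\]
Also \(\|(\omega-\psi_k)G_k^D\|=o(\delta_k)\), by H\"older's inequality
and Lemma~\ref{lem:cut}(c). So \eqref{eq:small} holds with
\(E_k\ll D^{-1/2}\). By Lemma~\ref{lem:orth}, outside a set of
probability \(o(1)\), the sum in \eqref{eq:der-reduced} differs from
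\[
 \mathcal X_D=\int_{x_1}^{x_2}\delta\,\partial_t\Theta_D(f)\,dx
\]
by a function of \(L^2\) norm \(O(D^{-1/6}\sqrt n)\).

\emph{The central limit theorem for fixed \(D\).}
The integrands of \(\mathcal X_D\) and \(\frac12\int\Ima f\,dx\) are
polynomials in \(f\), \(\delta\partial_tf\) and their conjugates. By
Lemma~\ref{lem:gauss}, each joint moment of the two integrals can be
computed with \(\gf\) in place of \(f\), with error \(o(1)\).

The Gaussian process \((\gf,\delta\partial_t\gf)\) is stationary in \(x\),
and its covariances are \(O(e^{-|x-x'|})\). A joint cumulant of the
integrands is a finite sum over connected Wick diagrams. Each diagram
contains a spanning tree, so it integrates to \(O_D(n)\). After division
of the two integrals by \(\sqrt n\), all cumulants of order at least
three therefore tend to zero.

Both integrals have mean zero, the first by invariance under vertical
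translation. They are uncorrelated, since \(\gf\mapsto-\gf\) preserves
one and changes the sign of the other. The variance of
\(\frac12\int\Ima\gf\,dx\) is \((\frac12+o(1))n\). The negative second
derivative of \eqref{eq:mcov} at \(h=0\), multiplied by
\(\delta\delta'\), is \(m\varrho(x-x')^{2m+1}\). Hence the variance of
\(\mathcal X_D\) is \((\kappa_D+o(1))n\), where
\[
 \kappa_D=\sum_{m\le D}\frac1{4m}\int_\R\varrho(x)^{2m+1}\,dx .
\]
The normalized pair thus converges to independent normal variables with
variances \(1/2\) and \(\kappa_D\). Finally let \(D\to\infty\). The
substitution \(w=\tanh(x/2)\) gives
\[
 \lim_{D\to\infty}\kappa_D=\frac14\int_\R\varrho\log\frac1{1-\varrho^2}\,dx
 =-\int_0^1\log\bigl(w^2(2-w^2)\bigr)\,dw
 =4-2\sqrt2\log(1+\sqrt2).\qedhere
\]
\end{proof}

\section{From arguments to zero counts}\label{sec:counts}

\begin{proof}[Proof of Corollary~\ref{cor:counts}]
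The function \(F_{\rm DH}\) is a linear combination of the
\(L\)-functions of the two nonreal characters modulo \(5\). Its Dirichlet
coefficients are real, the first being \(1\), and
\((5/\pi)^{s/2}\Gamma(\frac{1+s}2)F_{\rm DH}(s)\) is invariant under
\(s\mapsto1-s\). The argument principle gives
\[
 N_{F_{\rm DH}}(t)=\frac t{2\pi}\log\frac{5t}{2\pi e}
 +\frac1\pi X_{F_{\rm DH}}(t)+O(1),
\]
and Theorem~\ref{thm:poly} applies with all vertices of length one.

Now let \(F\) be \(\zeta-a\) or \(\zeta'\). Then \(m_0\) is \(m_a\) or
\(2\), respectively. By the functional equation, \(F\) has only finitely
many zeros with \(\Rea s\le-1\) and \(\Ima s>1\). For
\(-1\le\sigma\le1/2\) and large \(t\), the partial fraction formula gives
\begin{equation}\label{eq:monotone}
 \Rea\frac{\zeta'}\zeta(s)=-\frac12\log t+O(1)
 +\sum_\rho\frac{\sigma-1/2}{|s-\rho|^2}<0 ,
\end{equation}
as in Levinson--Montgomery~\cite{LM}. Also \(|\zeta(-1+it)|\to\infty\).
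So in both cases \(F/\zeta\) stays in a half-plane on the line
\(\sigma=-1\), above a fixed height.

Let \(Y_F\) be the change in \(\arg F\) from \(1/2+it\) to \(-1+it\).
Apply the argument principle to \(F/\zeta\), and add the
Riemann--von Mangoldt formula. The result is
\begin{equation}\label{eq:count}
 2\pi N_F(t)=t\log\frac t{2\pi em_0}+X_F+X_\zeta+(Y_F-Y_\zeta)+O(1).
\end{equation}

For \(F=\zeta'\), inequality \eqref{eq:monotone} gives
\(Y_F-Y_\zeta=O(1)\). By Theorem~\ref{thm:der}, the quantity
\(X_{\zeta'}+X_\zeta=2X_\zeta+(X_{\zeta'}-X_\zeta)\) is asymptotically
normal with variance \((2+\kappa)n\). Since
\((2+\kappa)n/(4\pi^2)=(1+\kappa/2)\Sigma^2\), this is the second
assertion.

For \(F=\zeta-a\), note that \(|\zeta(\sigma+it)|\) decreases on
\([-1,1/2]\), by \eqref{eq:monotone}. Let \(\sigma_a\) be the largest
point of this interval at which \(|\zeta|\ge|a|\). To its left,
\(1-a/\zeta\) has nonnegative real part. To its right, so does
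\(1-\zeta/a\). Hence \(Y_\zeta-Y_F\) differs by \(O(1)\) from the change
in \(\arg\zeta\) between \(1/2\) and \(\sigma_a\). The functional equation
gives
\[
 |Y_F-Y_\zeta|\le\int_{1/2}^{1-\sigma_a}
 \Bigl|\frac{\zeta'}\zeta(\sigma+it)\Bigr|\,d\sigma+O(1).
\]
It also gives
\(|\zeta(1-\sigma_2+it)|\asymp\exp(e^{n-x_2})\,|\zeta(\sigma_2+it)|\).
By \eqref{eq:increment}, this exceeds \(|a|\) with probability
\(1-o(1)\). On that event \(1-\sigma_a\le\sigma_2\), so \eqref{eq:L1}
shows that \(Y_F-Y_\zeta\) is negligible.

Apply Theorem~\ref{thm:poly} jointly to the polynomials \(z-a\) and
\(z\). It gives
\[
 \frac{X_{\zeta-a}+X_\zeta}{\sqrt{n/2}}\ \Rightarrow\
 \int_0^1\bigl(1+\mathbf1_{\{B_r>0\}}\bigr)\,dW_r
 \ \overset{\mathrm{law}}{=}\ \sqrt{1+3\sA}\;\sN ,
\]
because \(\int_0^1\mathbf1_{\{B_r>0\}}\,dr\) has the arcsine law. Since
\(\sqrt{n/2}/(2\pi)=\Sigma/2\), the first assertion follows from
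\eqref{eq:count}.
\end{proof}

\end{document}
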